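\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{A Short Proof of Quantitative Bounds in the\\ Homogeneous Polynomial Szemer\'edi Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Prendiville's theorem that a subset of $\{1,\dots,N\}$ with no non-trivial configuration $x, x+c_1y^k,\dots,x+c_ny^k$ has density $O((\log\log N)^{-c})$. The required inverse theorem for the Gowers norms is proved in full. In particular, the case $k=1$ is a short proof of Szemer\'edi's theorem with a bound of the shape obtained by Gowers.
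\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Szemer\'edi \cite{szemeredi} proved that dense subsets of $[N]:=\{1,\dots,N\}$ contain long arithmetic progressions. Using ergodic theory, Bergelson and Leibman \cite{BL} extended this to configurations $x, x+P_1(y),\dots,x+P_n(y)$, where the $P_i$ are integer polynomials vanishing at zero. Their argument supplies no density bound. The first bound for non-linear configurations of arbitrary length was the following result of Prendiville \cite{prendiville}, and our aim is to give it a simpler proof.

\begin{theorem}\label{main}
For all positive integers $n$ and $k$ there is $c(n,k)>0$ with the following property. Let $c_1,\dots,c_n\in\Z$, let $N\geq3$, and suppose that $A\subset[N]$ contains no configuration
\begin{equation}\label{config}
x,\quad x+c_1y^k,\quad\dots,\quad x+c_ny^k\qquad(y\in\Z\setminus\{0\}).
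\end{equation}
Then $|A|\ll_{\mathbf c,k}N(\log\log N)^{-c(n,k)}$.
\end{theorem}

The case $k=1$ is due to Gowers \cite{gowers}, following Roth \cite{roth}. S\'ark\"ozy \cite{sarkozy} treated $x,x+y^2$, and Green \cite{green} treated three-term progressions whose difference is a sum of two squares. Better bounds are now available for linear configurations \cite{LSS,openaiAP} and for square differences \cite{openaiSq}. Other families of polynomials are handled in \cite{PP,peluse,AS}. In the last of these, Altman and Sawhney use Theorem \ref{main} as an input, and remark that it can probably be improved by means of the quasipolynomial inverse theorem of Leng, Sah and Sawhney. As far as we know, the argument of \cite{prendiville} has remained the only proof of Theorem \ref{main} in general.

Most of the weight of that argument is carried by a variant of Gowers's local inverse theorem in which all common differences are $k$th powers. This variant is obtained by modifying nearly a hundred pages of \cite{gowers}, and the changes are outlined in \cite[\S6]{prendiville}. We replace all of this with the few pages of \S\S\ref{sec:recurrence}--\ref{sec:inverse}. The only results we quote are the Gowers--Cauchy--Schwarz inequality, the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke--Ruzsa inequality and Weyl's bound for small fractional parts of $\alpha r^m$. Freiman's theorem, Bohr sets and nilsequences play no part. As in \cite{prendiville}, the exponent $c(n,k)$ is effective but is not computed.

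The new ingredient is the proof of Proposition \ref{recurrence}, a recurrence statement for maps that are Freiman homomorphisms in each variable. It takes the place of Gowers's structure theory for such maps. Its closest antecedent is \cite[\S16]{gowers}, from which we take the idea of inducting on the number of variables by sampling slices and passing to smaller boxes. It also uses the majority argument from the linearity test of Blum, Luby and Rubinfeld \cite{BLR}.

The rest consists of known ideas, for which we include proofs. The density increment scheme is that of \cite{roth,gowers,green,prendiville}. Section \ref{sec:linear} condenses the form of PET induction \cite{bergelson,BL} used in \cite{prendiville}, and Lemma \ref{freiman} is from \cite[\S\S6--7]{gowers}. Our passage from one Gowers norm to the next resembles the degree lowering of Peluse \cite{peluseFF} and Peluse and Prendiville \cite{PP}.

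\section{The structure of the argument}\label{sec:structure}

Following \cite{prendiville}, we use the term \emph{$k$th power progression} for a set $a+r^k\cdot[L]$ with $r$ a positive integer. If $A$ lacks \eqref{config}, then so does $\{x: a+r^kx\in A\}$. It therefore suffices to show that such a set has increased density on a long $k$th power progression, and to iterate.

\begin{definition}[Gowers norms]
For $f:\Z\to\R$ and $h\in\Z^s$ put $\Delta_hf(x):=\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h)$, which is $f(x)$ when $s=0$. For $s\geq1$, finitely supported $f$ and an arithmetic progression $P$, define
\[
\norm{f}_{U^s}^{2^s}:=\sum_{h\in\Z^s}\sum_x\Delta_hf(x),\qquad
\norm{f}_{U^s(P)}^{2^s}:=|P|^{-s-1}\norm{f1_P}_{U^s}^{2^s}.
\]
\end{definition}

The quantity $\norm{f}_{U^s(P)}$ is at most $\sup|f|$, and is unchanged when $P$ is identified affinely with an interval. In \S\S\ref{sec:linear}--\ref{sec:local} we show that the count of configurations \eqref{config} is controlled by these norms on short intervals. The increment then comes from the following form of \cite[\S6]{prendiville}.

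\begin{theorem}[Local inverse theorem]\label{inverse}
For $s\geq1$ there is $C=C(s,k)$ with the following property. Let $0<\delta\leq1/2$, let $L\geq2$, and let $I$ be a $k$th power progression with $|I|\geq L^{\exp(\delta^{-C})}$. If $f:\Z\to[-1,1]$ satisfies $\norm{f}_{U^s(I)}\geq\delta$, then $I$ has a partition into $k$th power progressions $P$, each of length at least $L$, such that
\[
\sum_P\Big|\sum_{x\in P}f(x)\Big|\geq\delta^C|I|.
\]
\end{theorem}

We need two more definitions to describe the proof. The first follows the terminology of Gowers and Mili\'cevi\'c \cite{GM}. Write $\T:=\R/\Z$.

\begin{definition}[Multi-homomorphism]
Let $B\subset\Z^d$. A map $\phi:B\to\T$ is a \emph{multi-homomorphism} if
\[
\phi(a_1)+\phi(a_2)+\phi(a_3)=\phi(b_1)+\phi(b_2)+\phi(b_3)
\]
whenever the $a_i,b_i\in B$ lie on one axis-parallel line and $a_1+a_2+a_3=b_1+b_2+b_3$. When $d=1$ we call $\phi$ a \emph{Freiman homomorphism}.
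\end{definition}

\begin{definition}[Cube]
A \emph{cube} of \emph{side} $L$ and \emph{step} $q$ is a set $a+q\cdot[L]^d$, where $a\in\Z^d$ and $q$ is the $k$th power of a positive integer. When $d=0$, a cube is a single point labelled with a side and a step.
\end{definition}

A multi-homomorphism remains one if we restrict it to a subset, multiply it by an integer, fix a variable, or rescale a cube to $[L]^d$.

If $\norm{f}_{U^{d+2}([N])}$ is large, then standard arguments give a dense set $B\subset[N]^d$ and a multi-homomorphism $\phi$ on $B$ such that $\Delta_hf$ has a large Fourier coefficient at $\phi(h)$. Much of \cite{gowers} goes into finding a multilinear piece of $\phi$ and converting it into a polynomial phase. We need only a cube, of step $q$ say, on which $q\phi(h)$ is usually close to zero. The phase with frequency $\phi(h)$ is then nearly constant on short progressions of difference $q$, and this forces $f$ to have large $U^{d+1}$-norm on many of them. Repeating the step brings us down to $U^1$.

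To see why $q\phi$ is easier to handle than $\phi$, consider $\phi(x)=\beta\lfloor\alpha x\rfloor$. This is a Freiman homomorphism on the set where the fractional part of $\alpha x$ is less than $1/3$, and it is in general far from linear. However, its \emph{defect} $\phi(x)+\phi(y)-\phi(x+y)$ takes only the values $0$ and $-\beta$. As soon as $q\beta$ is close to an integer, $q\phi$ is close to a linear function on all of $\Z$.

In general we extend $\phi$ along lines in the first coordinate direction so that, on each line, its defect mostly takes few values. A small random sample of first coordinates sees the popular values on almost every line. Fixing the first coordinate leaves a function of $d-1$ variables, which we can make small by induction. Doing this for the sampled coordinates makes $q\phi$ nearly linear on most lines. A second use of the induction removes the slope, and a third removes the constant term. Rescaling a line multiplies the slope by a further factor of the step, so we prove the statement for $q^j\phi$ for every $j$.

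\subsection{Notation and quoted results}

We write $\E$ for an average, $\norm{\alpha}$ for the distance from $\alpha$ to $\Z$, $e(\alpha):=e^{2\pi i\alpha}$ and $\hat g(\alpha):=\sum_xg(x)e(\alpha x)$. A function is \emph{1-bounded} if it takes values in $[-1,1]$. The letters $H,L,M,N$ denote positive integers. Constants may depend on $n,k$ and on the indices $s,d,j$, but on nothing else. We always have $0<\delta\leq1/2$, and $X\gtrsim Y$ or $Y\lesssim X$ means that $X\geq\delta^CY$ for such a constant $C$.

We use the following four results. The second and third hold for finite non-empty sets $\Gamma$ in any abelian group and any $K\geq2$.

\begin{itemize}
\item \emph{Gowers--Cauchy--Schwarz} \cite[\S3]{gowers}. For finitely supported $f_\omega:\Z\to\R$,
\[
\Big|\sum_{h\in\Z^s}\sum_x\prod_{\omega\in\{0,1\}^s}f_\omega(x+\omega\cdot h)\Big|\leq\prod_\omega\norm{f_\omega}_{U^s}.
\]
\item \emph{Balog--Szemer\'edi--Gowers} \cite[\S2.5]{TV}. If $a+b=a'+b'$ has at least $|\Gamma|^3/K$ solutions in $\Gamma$, then some $\Gamma'\subset\Gamma$ has $|\Gamma'|\geq K^{-O(1)}|\Gamma|$ and $|\Gamma'+\Gamma'|\leq K^{O(1)}|\Gamma'|$.
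\item \emph{Pl\"unnecke--Ruzsa} \cite[\S6.5]{TV}. If $|\Gamma+\Gamma|\leq K|\Gamma|$, then $|l\Gamma-m\Gamma|\leq K^{l+m}|\Gamma|$ for $l,m\geq1$.
\item \emph{Weyl's bound} \cite[\S5]{gowers}. For each $m\geq1$ there is $\kappa_m>0$ such that $\min_{1\leq r\leq R}\norm{\alpha r^m}\ll_mR^{-\kappa_m}$ for all $\alpha\in\T$ and $R\geq1$.
\end{itemize}

\section{Differencing and linearisation}\label{sec:linear}

In this section we pass from a large polynomial average to a large average of the functions $\Delta_hf$.

\begin{lemma}[van der Corput]\label{vdc}
Let $g:\Z\to[-1,1]$ and $G:\Z^2\to[-1,1]$, and suppose that $g$ and each $G(\cdot,y)$ are supported on at most $N$ points. For $H\leq M$ we have
\[
\Big|\frac1N\sum_x\E_{y\in[M]}\,g(x)G(x,y)\Big|^2\ll\frac1H+\frac HM+\E_{h\in[H]}\Big|\frac1N\sum_x\E_{y\in[M]}\,G(x,y)G(x,y+h)\Big|.
\]
\end{lemma}

\begin{proof}
Shifting $y$ by at most $H$ changes any of these normalised averages by $O(H/M)$. We may therefore replace $G(x,y)$ on the left by $\E_{h\in[H]}G(x,y+h)$. Cauchy--Schwarz bounds the result by
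\[
\E_{h,h'\in[H]}\frac1N\sum_x\E_{y\in[M]}\,G(x,y+h)G(x,y+h').
\]
The terms with $h=h'$ contribute at most $1/H$. In the others we shift $y$ by $\min(h,h')$, noting that each value of $|h-h'|$ occurs at most $2H$ times.
\end{proof}

\begin{proposition}[Linearisation]\label{pet}
For $n\geq0$ there is $C=C(n,k)$ with the following property. Let $c_0,\dots,c_n$ be distinct integers with $|c_i|\leq1/\delta$, let $f$ be 1-bounded and supported on $[N]$, and let $L\geq\delta^{-C}$. If
\[
\Big|\sum_x\E_{y\in[L^2]}\prod_{i=0}^nf(x+c_iy^k)\Big|\geq\delta N,
\]
then $\E_{h\in[L]^d}|\sum_x\Delta_hf(x)|\gtrsim N$ for some $0\leq d\leq C$.
\end{proposition}

\begin{proof}
By a \emph{system} we mean a finite set $\cP\subset\Z[y]$ of polynomials of degree at most $k$ with zero constant term, in which each $p\in\cP$ carries a 1-bounded function $f_p$ supported on at most $N$ points. Its \emph{average} is
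\[
\sum_x\E_{y\in[L^2]}\prod_{p\in\cP}f_p(x+p(y)).
\]
Subtracting one member from all members does not change the average. Starting from $\{(c_i-c_0)y^k\}$, we construct a sequence of systems containing $0$, with coefficients $\lesssim1$ and averages $\gtrsim N$ in absolute value. We also maintain the following property: at least one member carries a translate of $f$, and every member of degree at least two does so.

Suppose that $\cP$ has a member of degree at least two. Apply Lemma \ref{vdc} with $g=f_0$ and with $H\lesssim1$ sufficiently large. For $\gtrsim H$ values of $h\in[H]$ we obtain
\begin{equation}\label{differenced}
\Big|\sum_x\E_{y\in[L^2]}\prod_{p\in\cP\setminus\{0\}}f_p(x+p(y))\,f_p(x+p(h)+p^h(y))\Big|\gtrsim N,
\end{equation}
where $p^h(y):=p(y+h)-p(h)$. The map $p\mapsto p^h$ is injective and preserves leading terms. If $p$ is linear then $p^h=p$, and we merge its two functions into $\Delta_{p(h)}f_p$. Otherwise the coefficient of $y^{\deg p-1}$ in $p^h$ determines $h$. By avoiding at most $|\cP|^2$ values, we can thus fix $h$ so that $p^h\notin\cP$ whenever $\deg p\geq2$.

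Let $p_*$ be a non-zero member of $\cP$ of least degree. The next system is
\[
\{p-p_*,\ p^h-p_*: p\in\cP\setminus\{0\}\},
\]
with the functions appearing in \eqref{differenced}. All members arising from polynomials of degree at least two carry translates of $f$. Other members occur only if $p_*$ is linear, and then they have degree at most one. So our property persists.

Let $w_i$ be the number of distinct leading coefficients among the members of degree $i$. A step leaves $w_i$ unchanged for $i>\deg p_*$ and reduces it by one for $i=\deg p_*$. Hence $(w_k,\dots,w_1)$ decreases lexicographically, and after $r$ steps its entries are at most $2^r(n+1)$. The finite sequences of vectors with these two properties form a finitely branching tree with no infinite branch. By K\"onig's lemma this tree is finite. The number of steps, and with it every implied constant above, is therefore bounded in terms of $n$ and $k$. In particular, all the steps are valid if $C$ is large enough.

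We arrive at a system $\{a_0y,\dots,a_dy\}$ with $d\ll1$, labelled so that $a_dy$ carries a translate of $f$. If $d=0$ we are done. Otherwise put $b_i:=a_d-a_{i-1}$ for $i\in[d]$, and $H:=\lfloor L/\max_i|b_i|\rfloor\gtrsim L$. For $i=1,\dots,d$ in turn, change variables so that the member with index $i-1$ is zero, and remove it by Lemma \ref{vdc}. This time we keep all the $\gtrsim H$ values $h_i$ for which the new average is $\gtrsim N$. The $i$th step applies $\Delta_{b_ih_i}$ to the last function, so in the end
\[
\Big|\sum_x\Delta_{(b_1h_1,\dots,b_dh_d)}f(x)\Big|\gtrsim N
\]
for $\gtrsim L^d$ tuples $h\in[H]^d$. Replacing $b_i$ by $|b_i|$ merely translates the summand, and the vectors $(|b_i|h_i)_i$ are distinct elements of $[L]^d$.
\end{proof}

\section{The local von Neumann theorem}\label{sec:local}

The next lemma turns an average of the functions $\Delta_hf$ into a local Gowers norm. We use it both here and in \S\ref{sec:inverse}.

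\begin{lemma}[Localisation]\label{localise}
Let $f$ be 1-bounded, let $Q\subset\Z^d$ be a cube of side $L$ and step $q$, and let $P$ be a progression of difference $q$ with $L\leq|P|\leq2L$. Then
\[
\E_{h\in Q}\Big|\sum_{x\in P}\Delta_hf(x)\Big|\ll|P|\,\norm{f}_{U^{d+1}(P)}.
\]
\end{lemma}

\begin{proof}
Write $Q=a+q\cdot[L]^d$ and $P=b+q\cdot[L']$. For $\omega\in\{0,1\}^d$ let $f_\omega(y):=f(b+\omega\cdot a+qy)$, cut off to $[L']$ if $\omega=0$ and to $[(d+2)L]$ otherwise. Then
\[
\sum_{h\in Q}\Big|\sum_{x\in P}\Delta_hf(x)\Big|^2\leq\sum_{m\in\Z^d}\Big(\sum_y\prod_\omega f_\omega(y+\omega\cdot m)\Big)^2\leq\prod_\omega\norm{f_\omega}_{U^{d+1}}^2\ll L^{d+2}\norm{f}_{U^{d+1}(P)}^2.
\]
The middle inequality is Gowers--Cauchy--Schwarz, after expanding the square, and the last uses the trivial bound for $\omega\neq0$. Now apply Cauchy--Schwarz in $h$.
\end{proof}

Taking $Q=[L]^d$ and using the triangle inequality gives the following.

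\begin{corollary}[Local von Neumann theorem]\label{neumann}
Under the hypotheses of Proposition \ref{pet} there is $1\leq s\ll1$ such that every partition of $[N]$ into intervals $I$ with $L\leq|I|\leq2L$ satisfies $\sum_I|I|\,\norm{f}_{U^s(I)}\gtrsim N$.
\end{corollary}

\section{Recurrence for multi-homomorphisms}\label{sec:recurrence}

We now prove the result on which the simplification rests.

\begin{proposition}[Recurrence]\label{recurrence}
Let $d\geq0$, $j\geq1$ and $0<\eps\leq1/2$. There is a positive integer $K\leq\exp(\eps^{-O(1)})$ with the following property. Let $L\geq2$ and $N\geq L^K$, let $\phi$ be a multi-homomorphism on $B\subset[N]^d$, and let $w:[N]^d\to[0,1]$. Then there are a cube $Q\subset[N]^d$, of side $L$ and step $q\leq L^K$, and a set $Y\subset Q$ such that
\[
\norm{q^j\phi(z)}\leq L^{-2}\quad(z\in B\cap Y)\qquad\text{and}\qquad\E_{z\in Q}\,w(z)1_Y(z)\geq\E_{z\in[N]^d}\,w(z)-\eps.
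\]
\end{proposition}

Call the mean of $w$ on the set under consideration its \emph{mass}. To \emph{discard} a point is to set $w$ equal to zero there, and the \emph{cost} of an operation is the loss of mass. So the proposition makes $q^j\phi$ small, at cost at most $\eps$, by passing to a cube and discarding points. Any larger value of $K$ also works.

The proof is by induction on $d$ and needs three lemmas.

\begin{lemma}[Simultaneous recurrence]\label{simultaneous}
Suppose that Proposition \ref{recurrence} holds for given $d$ and $j$. Then it holds for any $r\leq1/\eps$ multi-homomorphisms $\phi_1,\dots,\phi_r$ at once, each with its own domain but with the same $Q$ and $Y$.
\end{lemma}

\begin{proof}
Take the $K$ corresponding to $\eps^2$, and put $D:=jK+1$ and $L_i:=L^{D^{r-i}}$. Suppose that $N\geq L_0$, and start from $[N]^d$, which has step $q_0=1$. At stage $i$, rescale the current cube and apply the proposition to $q_{i-1}^j\phi_i$. At cost $\eps^2$ we obtain a subcube of side $L_i$ and step $q_i=q_{i-1}u$, with $u\leq L_i^K$, such that $\norm{q_i^j\phi_i}\leq L_i^{-2}$ at the surviving points of the domain of $\phi_i$. The same bound holds for the earlier maps, since $u^jL_{i-1}^{-2}\leq L_i^{-2}$. Also $q_iL_i\leq q_{i-1}L_{i-1}$, so that $q_r\leq L_0$. The total cost is at most $\eps$, and $D^r\leq\exp(\eps^{-O(1)})$.
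\end{proof}

For $d\geq1$ we write points of $\Z^d$ as $(x,h)$, with $x\in\Z$ and $h\in\Z^{d-1}$. The \emph{defect} of $F:[2N]\to\T$ at $(x,y)\in[N]^2$ is $F(x)+F(y)-F(x+y)$.

\begin{lemma}[Extension and sampling]\label{extension}
There is an absolute constant $C_0$ with the following property. Let $0<\eps\leq1/2$ and $d\geq1$, and let $\phi$ be a multi-homomorphism on $B\subset[N]^d$. Then there are a map $\Phi:[2N]\times[N]^{d-1}\to\T$ and a set $S\subset[N]^2$ with $|S|\leq\eps^{-C_0}$ such that:
\begin{enumerate}
\item[\rm(i)] $\Phi=\phi$ at all but at most $\eps N^d$ points of $B$.
\item[\rm(ii)] For each $x$, one can partition $[N]^{d-1}$ into at most $\eps^{-C_0}$ sets, on each of which $\Phi(x,\cdot)$ is a multi-homomorphism.
\item[\rm(iii)] All but at most $\eps N^{d-1}$ values of $h$ are \emph{well sampled}. This means that, for all but at most $\eps N^2$ pairs $(x,y)\in[N]^2$, the defect of $\Phi(\cdot,h)$ at $(x,y)$ equals its defect at some pair in $S$.
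\end{enumerate}
\end{lemma}

\begin{proof}
Put $B_h:=\{x:(x,h)\in B\}$ and $R:=\lceil18\eps^{-3}\rceil$. Let $t_0:=0$, and choose integers $t_1,\dots,t_R$ independently and uniformly from $(-N,2N]$. Let $S$ consist of $T:=\lceil2(R+1)^3\eps^{-2}\rceil$ further independent uniform samples from $[N]^2$.

If $|B_h|<\eps N$, set $\Phi(\cdot,h):=0$; such an $h$ is well sampled. For any other $h$, let $i(x)$ be the least $i$ with $x-t_i\in B_h$, and set
\[
\Phi(x,h):=\phi(x-t_{i(x)},h),
\]
or $\Phi(x,h):=0$ if there is no such $i$. Property (i) holds because $t_0=0$, and (ii) holds with $R+2$ sets.

Fix $h$ with $|B_h|\geq\eps N$. Call $(i(x),i(y),i(x+y))$ the \emph{type} of $(x,y)$, when all three indices exist. At a pair of type $(i_1,i_2,i_3)$ the defect is
\[
\phi(a,h)+\phi(b,h)-\phi(c,h),\qquad\text{where }a,b,c\in B_h\text{ and }a+b-c=t_{i_3}-t_{i_1}-t_{i_2}.
\]
A second pair of this type gives $a',b',c'\in B_h$ with $a+b+c'=a'+b'+c$. Since $\phi(\cdot,h)$ is a Freiman homomorphism, the defect depends only on the type.

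We now use the inequality $p(1-p)^m\leq1/m$, for $0\leq p\leq1$, twice. A given pair has no type with probability at most $3(1-\eps/3)^R\leq\eps^2/2$. Given the $t_i$, let $p_\tau$ be the proportion of pairs of type $\tau$. The expected proportion of pairs whose type does not occur in $S$ is
\[
\sum_\tau p_\tau(1-p_\tau)^T\leq(R+1)^3/T\leq\eps^2/2.
\]
Averaging over $h$, we can fix the $t_i$ and $S$ so that the defect fails to be matched in $S$ for at most a proportion $\eps^2$ of all triples $(x,y,h)$. Markov's inequality gives (iii).
\end{proof}

\begin{lemma}[Linearity test]\label{test}
Let $0<\eps\leq1/20$. Suppose that the defect of $F:[2N]\to\T$ has norm at most $\eta$ at all but at most $\eps N^2$ pairs. If $q$ and $M$ are positive integers with $qM\leq\eps N$, then there is $\sigma\in\T$ such that, for each $m\in[M]$,
\[
\norm{F(x+qm)-F(x)-m\sigma}\leq6m\eta
\]
for all but at most $4\eps N$ values of $x\in[N]$.
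\end{lemma}

\begin{proof}
Let $1\leq u\leq\eps N$. For all but at most $4\eps N^2$ pairs $(x,y)\in[N]^2$, both $(x+u,y)$ and $(x,y+u)$ lie in $[N]^2$ and have defect of norm at most $\eta$. Subtracting these defects shows that $F(x+u)-F(x)$ is within $2\eta$ of $F(y+u)-F(y)$. Fixing a suitable $y$, we find $\psi(u)\in\T$ such that
\begin{equation}\label{majority}
\norm{F(x+u)-F(x)-\psi(u)}\leq2\eta
\end{equation}
for all but at most $4\eps N$ values of $x\in[N]$.

Suppose that $u,v\geq1$ and $u+v\leq\eps N$. As $13\eps<1$, there is $x\in[N-u]$ for which \eqref{majority} holds at each of $(x,u)$, $(x+u,v)$ and $(x,u+v)$. Hence $\norm{\psi(u+v)-\psi(u)-\psi(v)}\leq6\eta$. By induction $\norm{\psi(qm)-m\psi(q)}\leq6(m-1)\eta$, and we take $\sigma:=\psi(q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recurrence}]
If $d=0$, then $\phi$ takes at most one value $\alpha$. Weyl's bound gives $r\leq L^{O(1)}$ with $\norm{\alpha r^{jk}}\leq L^{-2}$, and we take $q=r^k$.

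Now let $d\geq1$, and assume the result in dimension $d-1$ for the exponents $j$ and $j+1$. It suffices to achieve a cost of $16\eps$ when $\eps\leq1/20$. Take $\Phi$ and $S$ from Lemma \ref{extension}. We work on a product $P\times Q$, where $P$ is a progression and $Q$ is a $(d-1)$-dimensional cube, beginning with $[N]\times[N]^{d-1}$. To discard $h$ is to discard all of $P\times\{h\}$. At cost $2\eps$, discard the points of $B$ where $\Phi\neq\phi$ and the $h$ that are not well sampled. It remains to make $q^j\Phi$ small.

By (ii), we can apply Lemma \ref{simultaneous} in dimension $d-1$ to the pieces of several slices $\Phi(x,\cdot)$. We do so with the weight $h\mapsto\E_{x\in P}w(x,h)$, and with a power of $\eps$ in place of $\eps$. This gives an integer $K_0=K_0(d,j,k,\eps)$, with $1/\eps\leq K_0\leq\exp(\eps^{-O(1)})$, for which the following operation is available.

\begin{quote}
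$(*)$ Suppose that $Q$ has step $q$ and side at least $M^{K_0}$, where $M\geq2$. Let $l\in\{j,j+1\}$, and let $X\subset[2N]$ have at most $3\eps^{-C_0}$ elements. At cost $\eps$ we may replace $Q$ by a subcube of side $M$ and step $qu$, for an integer $u\leq M^{K_0}$, and discard some $h$, so that
\[
\norm{u^lq^j\Phi(x,h)}\leq M^{-2}\quad\text{for all $x\in X$ and all surviving $h$.}
\]
\end{quote}

Put $D:=(j+3)K_0$, $L_3:=2L$ and $L_{i-1}:=L_i^D$ for $i=3,2,1$. We show that $K:=2D^3$ is admissible. Note that $L_0\leq L^K\leq N$, and that
\begin{equation}\label{scales}
u^{j+1}L_i^2\leq\eps L_{i-1}\qquad\text{whenever }i\in\{1,2,3\}\text{ and }1\leq u\leq L_i^{K_0}.
\end{equation}
Every comparison of scales below follows from \eqref{scales}.

\medskip
\noindent\emph{Step 1: removing the defect.}
Apply $(*)$ with $M=L_1$ and $l=j$, taking $X$ to consist of $x$, $y$ and $x+y$ for all $(x,y)\in S$. Let $q_1$ be the resulting step, so that $q_1L_1\leq\eps N$. Each surviving $h$ is well sampled, so Lemma \ref{test} applies to $q_1^j\Phi(\cdot,h)$ with $\eta=3L_1^{-2}$. We obtain $\sigma(h)\in\T$ such that, for each $m\in[L_1]$,
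\begin{equation}\label{linear}
\big\lVert q_1^j\big(\Phi(x+q_1m,h)-\Phi(x,h)\big)-m\sigma(h)\big\rVert\leq18/L_1
\end{equation}
for all but at most $4\eps N$ values of $x\in[N]$.

\medskip
\noindent\emph{Step 2: removing the slope.}
By averaging, there is $x_0\in[N]$ such that \eqref{linear} with $(x,m)=(x_0,1)$ fails for at most $4\eps|Q|$ surviving $h$. Discard these, at cost $4\eps$. Apply $(*)$ with $M=L_2$, $l=j+1$ and $X=\{x_0,x_0+q_1\}$, and let $q_2=q_1u$ be the new step. Every surviving $h$ satisfies
\[
\norm{u^{j+1}\sigma(h)}\leq2L_2^{-2}+18u^{j+1}/L_1\leq3L_2^{-2}.
\]
For $m\in[L_2]$ we have $um\leq L_1$, so we may replace $m$ by $um$ in \eqref{linear} and multiply by $u^j$. Thus, for each surviving $h$ and each $m\in[L_2]$,
\begin{equation}\label{constant}
\big\lVert q_2^j\big(\Phi(x+q_2m,h)-\Phi(x,h)\big)\big\rVert\leq3mL_2^{-2}+18u^j/L_1\leq4/L_2
\end{equation}
for all but at most $4\eps N$ values of $x\in[N]$.

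\medskip
\noindent\emph{Step 3: removing the constant term.}
So far $P=[N]$. Extend $w$ by zero, choose $x_1\in[N]$ uniformly at random, and replace $P$ by $x_1+q_2\cdot[L_2]$. Since $q_2L_2\leq q_1L_1\leq\eps N$, the expected cost is at most $\eps$. Discard the points $(x_1+q_2m,h)$ for which \eqref{constant} fails with $x=x_1$, at expected cost at most $4\eps$. If $P\not\subset[N]$, which has probability at most $\eps$, discard everything. We can therefore fix $x_1$ with $P\subset[N]$ at a cost of at most $6\eps$.

Apply $(*)$ with $M=L_3$, $l=j$ and $X=\{x_1\}$, and let $q=q_2v$ be the new step. By \eqref{constant}, every surviving $(x,h)\in P\times Q$ satisfies
\[
\norm{q^j\Phi(x,h)}\leq L_3^{-2}+4v^j/L_2\leq2L_3^{-2}\leq L^{-2}.
\]

Finally, $Q$ splits into cubes of side $L$ and step $q$. Apart from fewer than $vL\leq\eps|P|$ elements, $P$ splits into progressions of length $L$ and difference $q$. At cost $\eps$ we may pass to one of the resulting $d$-dimensional cubes, and we let $Y$ be its set of surviving points. We have $q\leq q_2L_2\leq q_1L_1\leq L_0\leq L^K$. The preparation, the three steps and the final splitting cost at most $(2+1+5+7+1)\eps=16\eps$.
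\end{proof}

\section{The local inverse theorem}\label{sec:inverse}

To apply Proposition \ref{recurrence} we must produce a multi-homomorphism, which we do one line at a time. Let $\T_N$ denote the subgroup of $\T$ of order $2N$.

\begin{lemma}[Gowers]\label{freiman}
Let $g$ be 1-bounded and supported on $[N]$. Let $B\subset[N]$ with $|B|\geq\delta N$, and suppose that $\phi:B\to\T_N$ satisfies $|\widehat{\Delta_hg}(\phi(h))|\geq\delta N$ for all $h\in B$. Then $\phi$ is a Freiman homomorphism on some subset of $B$ of size $\gtrsim N$.
\end{lemma}

\begin{proof}
Put $V(\theta,u):=\sum_{h\in B}e(\theta h+u\phi(h))$ and $W(\theta,u):=|\widehat{\Delta_ug}(\theta)|^2$. Expanding the squares gives
\[
\delta^3N^3\leq\sum_{h\in B}|\widehat{\Delta_hg}(\phi(h))|^2=\sum_{|u|<N}\int_\T W(\theta,u)V(\theta,u)\,d\theta.
\]
We have $W\leq N^2$, and $\sum_u\int W\,d\theta\leq N^2$ by Parseval. H\"older's inequality therefore yields
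\[
\delta^{12}N^{12}\leq N^8\sum_{u\bmod 2N}\int_\T|V(\theta,u)|^4\,d\theta=2N^9E,
\]
where $E$ counts the solutions to $a+b=a'+b'$ in the graph of $\phi$. By Balog--Szemer\'edi--Gowers and Pl\"unnecke--Ruzsa, this graph has a subset $\Gamma$ with $|\Gamma|\gtrsim N$ and $|4\Gamma-3\Gamma|\lesssim N$.

Let $\Xi:=\{\xi:(0,\xi)\in3\Gamma-3\Gamma\}$. Since $\Gamma$ is a graph, its translates by the points $(0,\xi)$ with $\xi\in\Xi$ are disjoint subsets of $4\Gamma-3\Gamma$. Hence $|\Xi|\lesssim1$.

If $\xi\in\T_N$ is non-zero and $u\in[2N]$ is uniformly random, then $u\xi$ is uniform on a non-trivial subgroup of $\T$. So $\norm{u\xi}\geq1/4$ with probability at least $1/3$. It follows that there are integers $u_1,\dots,u_r$, with $r\ll\log(1/\delta)$, such that $\max_i\norm{u_i\xi}\geq1/4$ for every non-zero $\xi\in\Xi$. Pass to a subset $\Gamma'\subset\Gamma$, of size at least $12^{-r}|\Gamma|\gtrsim N$, on which each $u_i\phi(h)$ stays in a fixed half-open arc of length $1/12$. If $(0,\xi)\in3\Gamma'-3\Gamma'$, then $\norm{u_i\xi}<1/4$ for all $i$, and so $\xi=0$. Thus $\Gamma'$ is the graph of a Freiman homomorphism.
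\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
We induct on $s$. For $s=1$ the trivial partition works, so let $s=d+2$ with $d\geq0$. A product of $k$th powers is a $k$th power, so we may rescale and assume that $I=[N]$ and that $f$ is supported on $[N]$.

By hypothesis $\sum_{h\in\Z^d}\norm{\Delta_hf}_{U^2}^4\gtrsim N^{d+3}$. Each term is at most $N^3$, vanishes unless all $|h_i|<N$, and is unaffected by the signs of the $h_i$. Terms with some $h_i=0$ contribute $O(N^{d+2})$. Hence $\norm{\Delta_hf}_{U^2}^4\gtrsim N^3$ for all $h$ in a set $B\subset[N]^d$ of size $\gtrsim N^d$. Every 1-bounded $g$ supported on $[N]$ satisfies
\[
\norm{g}_{U^2}^4=\E_{\xi\in\T_N}|\hat g(\xi)|^4\leq N\max_{\xi\in\T_N}|\hat g(\xi)|^2,
\]
so there is $\phi:B\to\T_N$ with
\begin{equation}\label{frequency}
|\widehat{\Delta_hf}(\phi(h))|\gtrsim N\qquad(h\in B).
\end{equation}

Take each direction $i\in[d]$ in turn. There are $\gtrsim N^{d-1}$ lines in this direction containing $\gtrsim N$ points of $B$. On each of them $\Delta_hf=\Delta_{h_i}g$, where $g$ is obtained by differencing $f$ with the other coordinates of $h$. Apply Lemma \ref{freiman} to these lines, with a power of $\delta$ in place of $\delta$, and replace $B$ by the union of the resulting subsets. After $d$ rounds $\phi$ is a multi-homomorphism on $B$, and $|B|\geq2\eps N^d$ for some $\eps\gtrsim1$.

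Put $M:=\lceil L^{\exp(\delta^{-C'})}\rceil$, where $C'$ is a large constant on which the implied constants below do not depend. Let $K$ be given by Proposition \ref{recurrence} for $j=1$. If $C$ is large in terms of $C'$, then $N\geq M^{K+1}$. Applying the proposition with $w=1_B$, we find a cube $Q$ of side $M$ and step $q\leq M^K$, at least $\eps|Q|$ of whose points $h$ lie in $B$ and satisfy $\norm{q\phi(h)}\leq M^{-2}$.

As $qM\leq N$, we can partition $[N]$ into progressions $P$ of difference $q$ with $M\leq|P|\leq2M$. For the points $h$ just found, $e(\phi(h)x)$ varies by $O(1/M)$ on each $P$. So \eqref{frequency} implies that $\sum_P|\sum_{x\in P}\Delta_hf(x)|\gtrsim N$. Averaging over $h\in Q$ and applying Lemma \ref{localise}, we conclude that
\[
\sum_P|P|\,\norm{f}_{U^{s-1}(P)}\gtrsim N.
\]
Consequently, progressions $P$ with $\norm{f}_{U^{s-1}(P)}\gtrsim1$ cover $\gtrsim N$ points. If $C'$ is large enough, the induction hypothesis applies to each of them. Partitioning these accordingly, and leaving the others intact, gives the result.
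\end{proof}

\section{The density increment and its iteration}\label{sec:iteration}

\begin{lemma}[Density increment]\label{increment}
There is $C=C(n,k)$ with the following property. Let $c_1,\dots,c_n$ be distinct non-zero integers with $|c_i|\leq1/\delta$, let $L\geq2$, and let $N\geq L^{\exp(\delta^{-C})}$. If $A\subset[N]$ has density $\alpha\geq\delta$ and lacks \eqref{config}, then $A$ has density at least $\alpha+\delta^C$ on some $k$th power progression of length at least $L$.
\end{lemma}

\begin{proof}
Put $c_0:=0$, $f:=1_A-\alpha1_{[N]}$ and $M:=\lfloor N^{1/(4k)}\rfloor$. For $y\in[M^2]$ we have $|c_iy^k|\leq\sqrt N/\delta$. Substituting $1_A=\alpha1_{[N]}+f$, expanding, and removing the cut-offs $1_{[N]}$ therefore gives
\[
0=\sum_x\prod_{i=0}^n1_A(x+c_iy^k)=\alpha^{n+1}N+\sum_{J\neq\emptyset}\alpha^{n+1-|J|}\sum_x\prod_{i\in J}f(x+c_iy^k)+O(\sqrt N/\delta),
\]
where $J$ runs over subsets of $\{0,\dots,n\}$. Hence some non-empty $J$ satisfies
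\[
\Big|\sum_x\E_{y\in[M^2]}\prod_{i\in J}f(x+c_iy^k)\Big|\gtrsim N.
\]

Partition $[N]$ into intervals $I$ with $M\leq|I|\leq2M$. By Corollary \ref{neumann}, with a power of $\delta$ in place of $\delta$, there is $s\ll1$ such that intervals with $\norm{f}_{U^s(I)}\gtrsim1$ cover $\gtrsim N$ points. If $C$ is large enough, Theorem \ref{inverse} applies to each of them. Leaving the other intervals intact, we obtain a partition of $[N]$ into $k$th power progressions $P$, each of length at least $L$, with $\sum_P|\sum_{x\in P}f(x)|\gtrsim N$.

Since $\sum_xf(x)=0$, the positive inner sums account for half of this total. Therefore $\sum_{x\in P}f(x)\gtrsim|P|$ for some $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\alpha:=|A|/N$ is positive, in which case some $c_i$ is non-zero. Deleting zero and repeated coefficients does not change the hypothesis. Taking the least exponent over all lengths up to $n$, we may thus assume that the $c_i$ are distinct and non-zero.

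Put $\delta:=\alpha/(2\max_i|c_i|)$. With $C$ as in Lemma \ref{increment}, let $K:=\lceil\exp(\delta^{-C})\rceil$ and $r:=\lceil\delta^{-C}\rceil$. Suppose that $N\geq2^{K^r}$. We can then apply the lemma $r$ times, with $L=2^{K^{r-1}},\dots,2^K,2$. After each application we rescale the $k$th power progression to an interval, which preserves the absence of \eqref{config}. The final set has density at least $\alpha+r\delta^C>1$, which is impossible.

It follows that $\log\log N\leq r\log K\leq\delta^{-C'}$ for some $C'=C'(n,k)$. In other words,
\[
|A|\leq2\max_i|c_i|\cdot N(\log\log N)^{-1/C'}.\qedhere
\]
\end{proof}

\end{document}
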